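\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage{enumitem}
\usepackage[T1]{fontenc}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\us}{\underline{s}}
\newcommand{\ux}{\underline{x}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Fit}{\operatorname{Fit}}
\newcommand{\Syz}{\operatorname{Syz}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\vpd}{\operatorname{vpd}}
\newcommand{\depth}{\operatorname{depth}}
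\newcommand{\CI}{\operatorname{CI-dim}}
\newcommand{\CIu}{\operatorname{CI^{*}-dim}}

\newcommand{\Tag}[1]{\href{https://stacks.math.columbia.edu/tag/#1}{\texttt{#1}}}
\newcommand{\citestacks}[1]{\cite[Tag \Tag{#1}]{stacks}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Discu}[Thm]{Discussion}
\newtheorem{Exam}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ques}[Thm]{Question}
\numberwithin{equation}{section}

\title[Complete intersection dimension and direct sums]{Complete intersection dimension, strictly functorial ideals, and the direct sum problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the direct sum of two modules of finite complete intersection dimension can have infinite complete intersection dimension, even over an Artinian Gorenstein ring.
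In particular, the two-out-of-three property fails for this dimension.
We also show that finiteness of complete intersection dimension, of upper complete intersection dimension, and of virtual projective dimension are three different conditions, and that the last two do not localize.
All of this follows from one theorem, which realizes the solvability of an arbitrary finite system of polynomial equations as the existence of a quasi-deformation.
The obstructions are controlled by ideals that are strictly functorial for flat maps, in the terminology of Lyu.
\end{abstract}

\maketitle

Rings are commutative and local rings are Noetherian.
The maximal ideal of a local ring $R$ is $\fm_R$.
The trivial extension of a ring $R$ by a module $N$ is $R\ltimes N$.

For a local ring $R$ we put $R(\zeta)=R[\zeta]_{\fm_RR[\zeta]}$, where $\zeta$ is a variable.
We let $\widetilde R$ be the completion of $R$ if $R/\fm_R$ is infinite, and the completion of $R(\zeta)$ otherwise.

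A \emph{deformation} is a surjection of local rings whose kernel is generated by a regular sequence.
A \emph{quasi-deformation} of a local ring $R$ is a diagram $R\to R'\leftarrow Q$ made of a flat local map and a deformation.
Its \emph{fiber} is $R'/\fm_RR'$.
It is \emph{adapted} to a finite $R$-module $M$ if $\pd_Q(M\otimes_RR')<\infty$.

\section{Introduction}

Let $M$ be a finite module over a local ring $R$.
Following Avramov, Gasharov, and Peeva \cite{AGP97}, $M$ has \emph{finite complete intersection dimension}, written $\CI_RM<\infty$, if some quasi-deformation of $R$ is adapted to $M$.
The value of the dimension is then $\depth R-\depth M$, so only finiteness will concern us.
The subject of this article is a basic question that the definition leaves open.

\begin{Ques}[cf. {\cite{AGP97,Avr02,SW04}}]\label{ques:sum}
If two modules in a short exact sequence of finite $R$-modules have finite complete intersection dimension, does the third?
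Is the class of such modules at least closed under finite direct sums?
\end{Ques}

The answer is yes when $R$ is a complete intersection, and when one of the two modules has finite projective dimension.
In both cases a single quasi-deformation is adapted to the two modules.
The corresponding statement also holds for projective dimension, for G-dimension, and for Gerko's lower complete intersection dimension \cite{Ger01}.
The last of these differs from complete intersection dimension by \cite{Vel02}.

Two related invariants arise by restricting the flat map.
The \emph{virtual projective dimension} $\vpd_RM$ of Avramov \cite{Avr89} is finite if some quasi-deformation with $R'=\widetilde R$ is adapted to $M$.
The \emph{upper complete intersection dimension} $\CIu_RM$ of Takahashi \cite{Tak04} is finite if some quasi-deformation with regular fiber is adapted to $M$.
Thus
\begin{equation}\label{eq:chain}
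\vpd_RM<\infty\ \Longrightarrow\ \CIu_RM<\infty\ \Longrightarrow\ \CI_RM<\infty.
\end{equation}
One benefit of allowing all flat maps is that the last condition passes to localizations \cite[\S1]{AGP97}.

\begin{Ques}[cf. {\cite{AGP97,Vel02,Tak04,SW08}}]\label{ques:compare}
Can either implication in \eqref{eq:chain} be reversed?
Do the first two conditions pass to localizations?
\end{Ques}

We know of no earlier answer to either question.
We answer every part of both in the negative, with examples over Gorenstein rings.

\begin{Thm}[see Theorem \ref{thm:sum} and Corollary \ref{cor:twoofthree}]\label{thm:sumIntro}
Over every field there is an Artinian Gorenstein local algebra $R$ with cyclic modules $M_1,M_2$ such that
\[
\vpd_RM_1<\infty,\qquad \vpd_RM_2<\infty,\qquad \CI_R(M_1\oplus M_2)=\infty.
\]
Each of the three two-out-of-three implications in Question \ref{ques:sum} fails over $R$.
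\end{Thm}

The same ring shows that finite complete intersection dimension is preserved neither by Tor-independent tensor products nor by composition of surjective ring maps.
As for Question \ref{ques:compare}, we have

\begin{Thm}[see \S\ref{sec:compare}]\label{thm:compareIntro}
Each of the following occurs for some finite module $M$ over a Gorenstein local ring $R$ essentially of finite type over a field.
\begin{enumerate}[label=$(\roman*)$]
\item\label{cmp:upper} $R$ is Artinian, $\CI_RM<\infty$, and $\CIu_RM=\vpd_RM=\infty$.
\item\label{cmp:lci} $\CI_RM<\infty$, but no quasi-deformation adapted to $M$ has a complete intersection as its fiber.
\item\label{cmp:vpdloc} $\vpd_RM<\infty$, while for some prime $\fp$ we have $\vpd_{R_\fp}M_\fp=\infty$ and $\CIu_{R_\fp}M_\fp<\infty$.
\item\label{cmp:upperloc} $\CIu_RM<\infty$, while $\CIu_{R_\fp}M_\fp=\infty$ for some prime $\fp$.
\end{enumerate}
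The field is arbitrary in \ref{cmp:upper} and \ref{cmp:lci}, is $\bC$ in \ref{cmp:vpdloc}, and has characteristic $2$ in \ref{cmp:upperloc}.
\end{Thm}

In contrast with \ref{cmp:lci}, the fiber can always be taken Artinian \cite{SW08}.
Both theorems come from the construction behind our main result.

\begin{Thm}[see Theorem \ref{thm:universal}]\label{thm:universalIntro}
Let $C$ be a local ring and $X$ an affine $C$-scheme of finite type.
There are a finite free local $C$-algebra $R$ with Gorenstein closed fiber, and cyclic $R$-modules $M_1,M_2$ of finite virtual projective dimension, such that $M=M_1\oplus M_2$ has the following properties.
\begin{enumerate}[label=$(\roman*)$]
\item $\CI_RM<\infty$ if and only if $X(C')\neq\emptyset$ for some flat local map $C\to C'$.
\item $\CIu_RM<\infty$ if and only if $X(C')\neq\emptyset$ for some flat local map $C\to C'$ with regular closed fiber.
\item $\vpd_RM<\infty$ if and only if $X(\widetilde C)\neq\emptyset$.
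\end{enumerate}
\end{Thm}

Theorem \ref{thm:sumIntro} is the case where $C$ is a field and $X$ is empty.\\

The closest earlier examples known to us are those of Avramov, Henriques, and \c{S}ega \cite{AHS13}.
They found quotients by exact zero divisors that have infinite complete intersection dimension, by showing that the homotopy Lie algebra lacks suitable central elements of degree $2$.
That test cannot separate a direct sum from its summands, because central elements form a vector space.
Our obstruction is quadratic.
Its shape is suggested by Murphy's law for deformation spaces \cite{Vak06,Jel20}.
However, knowing the deformations of $R$ is not enough, since what gets deformed is an unknown flat $R$-algebra, and its fiber may be non-reduced.

Lyu \cite[\S\S9--12]{Lyu25} met a difficulty of this kind in the local lifting problem.
The earlier arguments there used the radical ideal of a bad locus, and such an ideal need not stay radical along a flat map with non-reduced fibers.
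Lyu's remedy is to use ideals, usually not radical, that are \emph{strictly functorial}: the ideal of the source generates the ideal of the target.
For the complete intersection property these are Fitting ideals coming from the cotangent complex, which is taken over $\bZ$ so that no compatible choice of Cohen presentations is needed.

Our argument resembles both parts of this idea, though none of the theorems of \cite{Lyu25} is used.
In \S\ref{sec:ideals} we bound the errors made in lifting relations to a deformation by a Fitting ideal and by colon ideals.
They are strictly functorial for all flat maps, so they can be computed in $R$.
In \S\ref{sec:algebra} we build $R$ together with elements $\gamma_l$ that avoid these ideals.
The $\gamma_l$ are nilpotent, so passing to radicals would lose the information.
We present the relevant part of $R$ over $\bZ$, because $Q$ need not be a $C$-algebra or even contain a field.
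The obstruction is obtained in \S\ref{sec:obstruction} as the list of coefficients of the $\gamma_l$.
Theorem \ref{thm:universalIntro} is proved in \S\ref{sec:points}, and \S\S\ref{sec:sum}--\ref{sec:compare} contain the applications.

\section{Strictly functorial ideals and deformations}\label{sec:ideals}

\begin{Def}\label{def:c}
Let $R$ be a ring and $\us=(s_1,\ldots,s_m)$ a sequence in $R$.
We put
\[
\Syz(\us;R)=\Big\{\rho\in R^m\ \Big|\ \sum_\nu s_\nu\rho_\nu=0\Big\},
\]
and we let $\fc(\us;R)$ be the ideal generated by all coordinates of all elements of $\Syz(\us;R)$.
This is the Fitting ideal $\Fit_{m-1}$ of the $R$-module $\us R$, see \citestacks{07Z6}.
\end{Def}

\begin{Lem}\label{lem:strict}
Let $R\to R'$ be a flat ring map.
Then the image of $\Syz(\us;R)$ generates the $R'$-module $\Syz(\us;R')$.
Moreover,
\[
\fc(\us;R')=\fc(\us;R)R'\qquad\text{and}\qquad(\us R':w)=(\us R:w)R'\quad(w\in R).
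\]
\end{Lem}
\begin{proof}
Flat base change preserves the kernels of $\us:R^m\to R$ and of $w:R\to R/\us R$.
\end{proof}

\begin{Discu}\label{discu:delta}
Let $R\to R'$ be flat, and let $R'=Q/tQ$, where $t$ is a nonzerodivisor of a ring $Q$.
Fix lifts to $Q$ of the images of the $s_\nu$ in $R'$, and denote them by $s_\nu$ again.

Given $\rho\in\Syz(\us;R')$, lift it to $\widetilde\rho\in Q^m$ and write $\sum s_\nu\widetilde\rho_\nu=t\omega$.
Replacing $\widetilde\rho$ by $\widetilde\rho+t\rho'$ adds $\sum s_\nu\rho'_\nu$ to $\omega$.
Hence $\rho\mapsto\omega$ is a well-defined $R'$-linear map
\[
\delta:\Syz(\us;R')\longrightarrow R'/\us R'.
\]
It is the usual connecting map of Koszul homology, evaluated on cycles.
We also apply $\delta$ to elements of $\Syz(\us;R)$, through their images.
\end{Discu}

\begin{Lem}\label{lem:bounds}
In the setting of Discussion \ref{discu:delta}, let $\fb$ be an ideal of $R$ containing $\us R+\fc(\us;R)$.
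Let $\fB\subseteq Q$ be the preimage of $\fb R'$.
\begin{enumerate}[label=$(\roman*)$]
\item\label{bd:entries} If $\rho\in Q^m$ and $\sum s_\nu\rho_\nu\in tQ$, then $\rho_\nu\in\fB$ for all $\nu$.
\item\label{bd:killed} If $\rho\in\Syz(\us;R)$ is killed by an element $w\in R$ with $(\us R:w)\subseteq\fb$, then $\delta(\rho)\in\fb R'/\us R'$.
\item\label{bd:colon} If $\delta(\rho)\in\fb R'/\us R'$ for all $\rho\in\Syz(\us;R)$, then $(\us Q:t)\subseteq\fB$.
\end{enumerate}
\end{Lem}
\begin{proof}
Each part uses one assertion of Lemma \ref{lem:strict}.
In \ref{bd:entries}, the image of $\rho_\nu$ lies in $\fc(\us;R')=\fc(\us;R)R'\subseteq\fb R'$.
In \ref{bd:killed}, linearity gives $w\delta(\rho)=0$, and $(\us R':w)=(\us R:w)R'\subseteq\fb R'$.

In \ref{bd:colon}, the hypothesis concerns a generating set of $\Syz(\us;R')$, so the whole image of $\delta$ lies in $\fb R'/\us R'$.
If $t\omega=\sum s_\nu\rho_\nu$ in $Q$, then the class of $\omega$ is the value of $\delta$ on the reduction of $\rho$.
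Thus $\omega\in\fB$.
\end{proof}

\section{The algebra of a system of quadratic forms}\label{sec:algebra}

In \S\S\ref{sec:algebra}--\ref{sec:points} we work with the following data.

\begin{Discu}\label{discu:data}
Let $C$ be a local ring and let $n\geq2$.
Let $E$ be the set of two-element subsets of $\{1,\ldots,n\}$.
Fix quadratic forms without square terms
\[
q_l=\sum_{e=\{i,j\}\in E}c_{le}T_iT_j\in C[T_1,\ldots,T_n]\qquad(1\leq l\leq r).
\]
Let $\ux=(x_1,\ldots,x_n)$ be variables, and put $a_e=x_ix_j$ for $e=\{i,j\}$.
We call a $C[\ux]$-algebra $D$ \emph{admissible} if
\[
q_l(x_1^3,\ldots,x_n^3)=\sum_ec_{le}a_e^3
\]
vanishes in $D$ for every $l$.
\end{Discu}

\begin{Discu}\label{discu:A}
Let $D$ be admissible.
Let $N$ be the graded free $D$-module with basis
\[
\alpha\ \ (\text{degree }0),\quad
\beta_e\ \ (\text{degree }1),\quad
\beta'_e,\gamma_l\ \ (\text{degree }2),\quad
\gamma'_l,\gamma''_l\ \ (\text{degree }3),
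\]
where $e\in E$ and $1\leq l\leq r$.
Define $D$-linear endomorphisms $u,v$ of degree $1$ by
\begin{align*}
u\alpha&=\sum_ea_e\beta_e, & u\beta_e&=\beta'_e, & u\beta'_e&=0, & u\gamma_l&=\gamma'_l,\\
v\alpha&=0, & v\beta_e&=a_e^2\sum_lc_{le}\gamma_l, & v\beta'_e&=a_e^2\sum_lc_{le}\gamma'_l, & v\gamma_l&=\gamma''_l.
\end{align*}
They commute.
For reasons of degree it is enough to test this on $\beta_e$, where it is clear, and on $\alpha$, where
\[
vu\alpha=\sum_l\Big(\sum_ec_{le}a_e^3\Big)\gamma_l=0=uv\alpha
\]
by admissibility.
Since $v\alpha=u^3\alpha=0$, every cubic monomial in $u,v$ kills $N$.
We may therefore form the $D$-algebra
\[
\cA(D)=\big(D[u,v]/(u,v)^3\big)\ltimes N.
\]
\end{Discu}

The next step serves only to make our rings Gorenstein.

\begin{Discu}\label{discu:R}
Put $\cA'=\cA(D)[w_1,w_2]/(w_1,w_2)^2$ and
\[
\cR(D)=\cA'\ltimes\Hom_D(\cA',D).
\]
This is a finite free $D$-algebra, and its formation commutes with base change in $D$.
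It has an augmentation to $D$ with nilpotent kernel, so it is local if $D$ is.

Write $\cA=\cA(D)$ and $\cA^\vee=\Hom_D(\cA,D)$.
Let $1^*,w_1^*,w_2^*$ be dual to $1,w_1,w_2$, so that $w_i1^*=0$, $w_iw_i^*=1^*$, and $w_iw_j^*=0$ for $i\neq j$.
As an $\cA$-module,
\begin{equation}\label{eq:summands}
\cR(D)=\cA\oplus\cA w_1\oplus\cA w_2\oplus\cA^\vee1^*\oplus\cA^\vee w_1^*\oplus\cA^\vee w_2^*.
\end{equation}
Each of the last five summands is killed by $w_1$ or by $w_2$.
Their sum is an ideal, with quotient $\cA$.
\end{Discu}

\begin{Def}\label{def:R}
The algebra $B=C[\ux]/(x_1^3,\ldots,x_n^3)$ is admissible.
We put
\[
A=\cA(B),\qquad R=\cR(B),\qquad \us=\big(u,\ v,\ (a_e)_{e\in E}\big).
\]
Let $R_+$ be the sum of the last five summands in \eqref{eq:summands}.
Define ideals of $R$ by
\[
\fb=R_++\big(\ux,\ u,\ v,\ \alpha,\ (\beta_e)_{e\in E}\big),\qquad \fa=\fb+(\gamma_1,\ldots,\gamma_r).
\]
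\end{Def}

\begin{Lem}\label{lem:Rbasic}
The ring $R$ is local, and it is finite free over $B$ and over $C$.
The ideal $\fa$ is nilpotent and $R/\fa=C$.
The ring $R/\fm_CR$ is Gorenstein.
\end{Lem}
\begin{proof}
Only the last assertion needs comment, and for it we may assume $C$ is a field.
Then $B$ is Artinian Gorenstein, so $\Hom_B(\cA',B)$ is the canonical module of the Artinian local ring $\cA'$.
The trivial extension by the canonical module is Gorenstein \cite[Theorem 3.3.6 and its proof]{BH98}.
\end{proof}

\begin{Lem}\label{lem:ideals}
The following hold.
\begin{enumerate}[label=$(\roman*)$]
\item\label{id:free} $\fa/\fb$ is a free $R/\fa$-module with basis $\gamma_1,\ldots,\gamma_r$.
\item\label{id:fitting} $\us R+\fc(\us;R)\subseteq\fb$.
\item\label{id:colon} $(\us R:w_i)\subseteq\fb$ for $i=1,2$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\Gamma=C[\gamma_1,\ldots,\gamma_r]/(\gamma_1,\ldots,\gamma_r)^2$.
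Since $a_e^2\in(\ux)^3$, the formulas of Discussion \ref{discu:A} show that there is a map of $C[\ux,u,v]$-algebras
\[
\phi:R\longrightarrow\Gamma[\ux,u,v]\big/\big((\ux)^3+(u,v)^2\big)
\]
that kills $R_+,\alpha,\beta_e,\beta'_e$ and sends $\gamma_l,\gamma'_l,\gamma''_l$ to $\gamma_l,u\gamma_l,v\gamma_l$.
Let $\phi_0:R\to\Gamma$ be $\phi$ followed by evaluation at $\ux=u=v=0$.
It kills $\fb$, and $R/\fb$ is spanned over $C$ by $1,\gamma_1,\ldots,\gamma_r$.
Hence $\phi_0$ identifies $R/\fb$ with $\Gamma$, which gives \ref{id:free}.

The members of $\us$ are monomials, none of which divides another, and they are part of the monomial $\Gamma$-basis of the target of $\phi$.
So for any tuple $\rho$ in $R$, the coefficient of the monomial $s_\nu$ in $\phi(\sum_\mu s_\mu\rho_\mu)$ is $\phi_0(\rho_\nu)$.
If $\rho\in\Syz(\us;R)$, it follows that $\rho_\nu\in\fb$.
As $\us R\subseteq\fb$, this proves \ref{id:fitting}.

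Finally, let $y=y_0+y_+$ with $y_0\in A$ and $y_+\in R_+$.
The component of $yw_i$ in the summand $Aw_i\cong A$ is $y_0w_i$.
Thus $yw_i\in\us R$ forces $y_0\in\us A$, and so $y\in\fb$.
\end{proof}

We now present $A$ over $\bZ$.

\begin{Discu}\label{discu:presentation}
Choose a surjection $P_0\to C$ from a polynomial ring over $\bZ$, possibly in infinitely many variables, and let $K$ be its kernel.
Lift each $c_{le}$ to $P_0$, keeping its name.
Put
\[
P=P_0[\ux,u,v],\qquad \fk=KP+(x_1^3,\ldots,x_n^3)P,
\]
so that $P/\fk=B[u,v]$.
We regard $\us$ as a sequence in $P$.

Let $L$ be the free $P$-module on symbols $\mathbf1,\alpha,\beta_e,\gamma_l$.
Let $\varepsilon:L\to A$ be the evident $P$-linear surjection, and let $I=\ker\varepsilon$.
Let $H\subseteq L$ be the submodule generated by
\begin{gather}
u^iv^j\mathbf1\ \ (i+j=3),\qquad u^iv^j\gamma_l\ \ (i+j=2),\label{eq:rel1}\\
u^2\beta_e,\label{eq:rel2}\\
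g_1=u\alpha-\sum_ea_e\beta_e,\qquad g_2=v\alpha,\qquad h_e=v\beta_e-a_e^2\sum_lc_{le}\gamma_l.\label{eq:rel3}
\end{gather}
By inspection, $H\subseteq I\cap\us L$.
\end{Discu}

\begin{Lem}\label{lem:intersection}
We have $I\cap\us L\subseteq H+(\ux,u,v)I$.
\end{Lem}
\begin{proof}
The relations above show that $L/(H+\fk L)$ is spanned over $B$ by
\[
u^iv^j\mathbf1\ \ (i+j\leq2),\quad\alpha,\quad\beta_e,\quad u\beta_e,\quad\gamma_l,\quad u\gamma_l,\quad v\gamma_l.
\]
These elements map to a $B$-basis of $A$, so $I=H+\fk L$.
As $H\subseteq\us L$ and $L$ is free, we get $I\cap\us L=H+(\fk\cap\us P)L$.
It remains to prove $\fk\cap\us P\subseteq(\ux,u,v)\fk$.

Both $\fk$ and $\us P$ are homogeneous for the grading of $P$ by monomials in $\ux,u,v$.
So it suffices to treat a nonzero term $p\mu$ in the intersection, with $p\in P_0$ and $\mu$ a monomial.
Then $\mu$ is divisible by $u$, by $v$, or by some $x_ix_j$ with $i\neq j$.
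In particular $\mu$ is neither $1$ nor one of the $x_i^3$.
Since $p\mu\in\fk$, either $p\in K$ or some $x_i^3$ divides $\mu$.
In both cases $p\mu\in(\ux,u,v)\fk$.
\end{proof}

\section{The obstruction}\label{sec:obstruction}

\begin{Thm}\label{thm:obstruction}
Let $R$ be as in Definition \ref{def:R} and let $R\to R'$ be a flat ring map.
Assume $R'=Q/tQ$, where $t$ is a nonzerodivisor of a ring $Q$.
Choose lifts $x_i\in Q$ of the images of the $x_i$ in $R'$, and write $x_i^3=t\xi_i$.
Then
\[
q_l(\xi_1,\ldots,\xi_n)=0\quad\text{in }R'/\fa R'\qquad(1\leq l\leq r).
\]
\end{Thm}
\begin{proof}
As $P$ is a polynomial ring over $\bZ$, the map $P\to A\to R'$ lifts to a ring map $P\to Q$ sending each $x_i$ to the chosen lift.
This fixes lifts of $\us$, and with them the map $\delta$ of Discussion \ref{discu:delta}.
By Lemma \ref{lem:ideals}\ref{id:fitting}, we may apply Lemma \ref{lem:bounds} to $\fb$.
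Let $\fB\subseteq Q$ be the preimage of $\fb R'$.

Lift $L\to A\to R'$ to a $P$-linear map $\widetilde\varepsilon:L\to Q$.
It sends $I$ into $tQ$, so there is a unique $P$-linear map
\[
\partial:I\longrightarrow Q\qquad\text{with}\qquad\widetilde\varepsilon(g)=t\,\partial(g).
\]

We first show that $\partial(H)\subseteq\fB$.
Each generator in \eqref{eq:rel1} is a member of a pair $g,g'$ of such generators with $vg=ug'$.
Then $v\partial(g)-u\partial(g')=0$, and Lemma \ref{lem:bounds}\ref{bd:entries} gives $\partial(g),\partial(g')\in\fB$.
For \eqref{eq:rel2} we use the identity
\[
v\cdot(u^2\beta_e)-u\cdot(uh_e)-a_e\cdot\Big(a_e\sum_lc_{le}u^2\gamma_l\Big)=0
\]
in $L$.
The three elements in parentheses lie in $I$, so applying $\partial$ gives $\partial(u^2\beta_e)\in\fB$ in the same way.
For \eqref{eq:rel3} we use the identity
\[
vg_1-ug_2+\sum_ea_eh_e=-\sum_l\Big(\sum_ec_{le}a_e^3\Big)\gamma_l
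\]
in $L$.
In $Q$ we have $a_e^3=t^2\xi_i\xi_j$ for $e=\{i,j\}$.
Applying $\widetilde\varepsilon$ and cancelling one factor $t$, we obtain
\begin{equation}\label{eq:key}
v\,\partial(g_1)-u\,\partial(g_2)+\sum_ea_e\,\partial(h_e)=-t\omega,
\end{equation}
where
\[
\omega=\sum_l\Big(\sum_{e=\{i,j\}}c_{le}\xi_i\xi_j\Big)\widetilde\varepsilon(\gamma_l).
\]
By Lemma \ref{lem:bounds}\ref{bd:entries} again, $\partial(g_1)$, $\partial(g_2)$, and all $\partial(h_e)$ lie in $\fB$.
This proves $\partial(H)\subseteq\fB$.
Since $\fB$ contains $\ux,u,v$, Lemma \ref{lem:intersection} now yields
\begin{equation}\label{eq:partial}
\partial(I\cap\us L)\subseteq\fB.
\end{equation}

Next we show that $\delta(\rho)\in\fb R'/\us R'$ for every $\rho\in\Syz(\us;R)$.
The sequence $\us$ lies in $A$, so we may assume that all coordinates of $\rho$ lie in a single summand of \eqref{eq:summands}.
If this is one of the last five, then $\rho$ is killed by $w_1$ or $w_2$, and Lemmas \ref{lem:ideals}\ref{id:colon} and \ref{lem:bounds}\ref{bd:killed} apply.
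If it is $A$, choose $\lambda_\nu\in L$ with $\varepsilon(\lambda_\nu)=\rho_\nu$.
Then $g=\sum s_\nu\lambda_\nu$ lies in $I\cap\us L$, and $\sum s_\nu\widetilde\varepsilon(\lambda_\nu)=t\,\partial(g)$.
So $\delta(\rho)$ is the class of $\partial(g)$, and \eqref{eq:partial} applies.

Lemma \ref{lem:bounds}\ref{bd:colon} therefore gives $(\us Q:t)\subseteq\fB$.
By \eqref{eq:key} we get $\omega\in\fB$, which means
\[
\sum_lq_l(\xi_1,\ldots,\xi_n)\gamma_l\in\fb R'.
\]
By flatness and Lemma \ref{lem:ideals}\ref{id:free}, the module $\fa R'/\fb R'=(\fa/\fb)\otimes_RR'$ is free over $R'/\fa R'$ with basis $\gamma_1,\ldots,\gamma_r$.
The theorem follows.
\end{proof}

\section{Quasi-deformations and points of schemes}\label{sec:points}

We recall the cohomology operators of Gulliksen \cite{Gul74} and Eisenbud \cite{Eis80}; see \cite[\S9.1]{Avr98}.

\begin{Discu}\label{discu:operators}
Let $Q\to R'$ be a deformation, with kernel generated by a regular sequence $t_1,\ldots,t_c$, and let $k'$ be the residue field.
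Let $(F,d)$ be a resolution of a finite $R'$-module $M'$ by finite free modules.
Lift $d$ to a sequence $\widetilde d$ of maps of free $Q$-modules, and write $\widetilde d^{\,2}=\sum_jt_j\chi_j$.
The $\chi_j$ induce commuting operators of degree $2$ on $\Ext^*_{R'}(M',k')$.
Gulliksen's theorem states that if $\pd_QM'<\infty$, then $\Ext^*_{R'}(M',k')$ is a finite module over $k'[\chi_1,\ldots,\chi_c]$.
\end{Discu}

\begin{Discu}\label{discu:modules}
Let $R$ be as in Definition \ref{def:R}.
For a nonempty set $\sigma\subseteq\{1,\ldots,n\}$, put
\[
M_i=R/x_iR,\qquad M_\sigma=\bigoplus_{i\in\sigma}M_i,\qquad S_\sigma=R/(x_i\mid i\in\sigma).
\]
Let $F^{(i)}$ be the complex
\[
\cdots\longrightarrow R\xrightarrow{\ x_i\ }R\xrightarrow{\ x_i^2\ }R\xrightarrow{\ x_i\ }R.
\]
Then $\bigotimes_{i\in\sigma}F^{(i)}$ is a minimal free resolution of $S_\sigma$.
Indeed, the analogous statement over $B=\bigotimes_iC[x_i]/(x_i^3)$ follows from the K\"unneth formula, all modules involved being free over $C$, and $R$ is free over $B$.
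\end{Discu}

\begin{Lem}\label{lem:minimalgenerator}
Let $R\to R'\leftarrow Q$ be a quasi-deformation adapted to $M_\sigma$ or to $S_\sigma$, and let $J=\ker(Q\to R')$.
For any lifts $x_i\in Q$ and every $i\in\sigma$, we have $x_i^3\in J\setminus\fm_QJ$.
\end{Lem}
\begin{proof}
A quasi-deformation adapted to $M_\sigma$ is adapted to each summand $M_i=S_{\{i\}}$, so it suffices to treat $S_\sigma$.
Let $F=R'\otimes_R\bigotimes_{i\in\sigma}F^{(i)}$.
Since $F$ is minimal, $\Ext^*_{R'}(S_\sigma\otimes_RR',k')$ is the graded dual of $F\otimes k'$.
It is thus graded by $\bZ_{\geq0}^\sigma$, and every graded piece has dimension $1$.

Lift the differential using the same formulas over $Q$.
The mixed terms in $\widetilde d^{\,2}$ cancel, so $\widetilde d^{\,2}=\sum_{i\in\sigma}x_i^3\tau_i$, where $\tau_i$ is the shift by $2$ in the $i$th tensor factor.
Write $x_i^3=\sum_jb_{ij}t_j$.
Then we can take $\chi_j=\sum_ib_{ij}\tau_i$.

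Suppose $x_i^3\in\fm_QJ$ for some $i\in\sigma$.
For this $i$ we may choose all $b_{ij}$ in $\fm_Q$.
Every $\chi_j$ then preserves the $i$th coordinate of the grading on $\Ext$.
That coordinate is unbounded, so $\Ext$ is not finite over the operators.
This contradicts Discussion \ref{discu:operators}.
\end{proof}

\begin{Def}
A \emph{$\sigma$-zero} in a $C$-algebra $C'$ is a common zero $\xi\in C'^n$ of $q_1,\ldots,q_r$ such that $\xi_i$ is a unit for every $i\in\sigma$.
\end{Def}

\begin{Thm}\label{thm:criterion}
Let $R$ be as in Definition \ref{def:R} and let $\sigma$ be nonempty.
\begin{enumerate}[label=$(\roman*)$]
\item\label{cr:construct} Let $C\to C'$ be a flat local map such that $C'$ has a $\sigma$-zero, and put $R'=R\otimes_CC'$.
Then there is a quasi-deformation $R\to R'\leftarrow Q$ adapted to $M_\sigma$.
\item\label{cr:extract} Let $R\to R'\leftarrow Q$ be a quasi-deformation adapted to $M_\sigma$ or to $S_\sigma$, and assume the residue field of $R'$ is infinite.
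Put $C'=R'/\fa R'$.
Then $C\to C'$ is a flat local map and $C'$ has a $\sigma$-zero.
\end{enumerate}
In both cases, the fiber of the quasi-deformation is $C'/\fm_CC'$.
\end{Thm}
\begin{proof}
The last assertion holds because $R/\fa=C$ and, in both cases, $R'/\fa R'=C'$.

For \ref{cr:construct}, let $\xi$ be a $\sigma$-zero and let $t$ be a variable.
Put
\[
V=C'[t]_{(\fm_{C'},t)},\qquad D=V[\ux]/(x_1^3-t\xi_1,\ldots,x_n^3-t\xi_n).
\]
The ring $D$ is local and finite free over $V$.
It is admissible, since $q_l(x_1^3,\ldots,x_n^3)=t^2q_l(\xi)=0$.
Let $Q=\cR(D)$.
This local ring is free over $V$, so $t$ is a nonzerodivisor on it, and
\[
Q/tQ=\cR(B\otimes_CC')=R'.
\]
For $i\in\sigma$, the element $x_i^3$ is a unit multiple of $t$.
Hence $x_i$ is a nonzerodivisor of $Q$, and $M_i\otimes_RR'=Q/x_iQ$ has projective dimension $1$ over $Q$.

For \ref{cr:extract}, the map $C\to C'$ is a base change of $R\to R'$, so it is flat and local.
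Let $J=\ker(Q\to R')$ and choose lifts $x_i\in Q$.
By Lemma \ref{lem:minimalgenerator}, the classes of $x_i^3$ in $J/\fm_QJ$ are nonzero for $i\in\sigma$.
As the residue field is infinite, some hyperplane contains none of them.
Choose minimal generators $t,t_2,\ldots,t_c$ of $J$ such that $t_2,\ldots,t_c$ span this hyperplane.
They form a regular sequence in any order.
Thus $t$ is a nonzerodivisor of $Q_1=Q/(t_2,\ldots,t_c)$, and $Q_1/tQ_1=R'$.
In $Q_1$ we have $x_i^3=t\xi_i$ for all $i$, with $\xi_i$ a unit for $i\in\sigma$.
By Theorem \ref{thm:obstruction}, the image of $\xi$ in $C'^n$ is a $\sigma$-zero.
\end{proof}

\begin{Rem}\label{rem:finitefield}
The hypothesis on the residue field in \ref{cr:extract} can always be arranged.
Indeed, if $R\to R'\leftarrow Q$ is adapted to a module, so is $R\to R'(\zeta)\leftarrow Q(\zeta)$.
If the old fiber is regular, or a complete intersection, then so is the new one.
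\end{Rem}

We can now prove a more precise form of Theorem \ref{thm:universalIntro}.

\begin{Thm}\label{thm:universal}
Let $C$ be a local ring and $X$ an affine $C$-scheme of finite type.
There are a finite free local $C$-algebra $R$ with Gorenstein closed fiber, such that $\Spec(R)\to\Spec(C)$ is bijective, and cyclic $R$-modules $M_1,M_2$ of finite virtual projective dimension, with the following properties.
Put $M=M_1\oplus M_2$ and let $\fp\in\Spec(C)=\Spec(R)$.
\begin{enumerate}[label=$(\roman*)$]
\item\label{un:ci} $\CI_{R_\fp}M_\fp<\infty$ if and only if $X(C')\neq\emptyset$ for some flat local map $C_\fp\to C'$.
\item\label{un:fiber} Some quasi-deformation of $R_\fp$ with regular (resp. complete intersection) fiber is adapted to $M_\fp$ if and only if $X(C')\neq\emptyset$ for some flat local map $C_\fp\to C'$ with regular (resp. complete intersection) closed fiber.
\item\label{un:vpd} $\vpd_{R_\fp}M_\fp<\infty$ if and only if $X(\widetilde{C_\fp})\neq\emptyset$.
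\end{enumerate}
\end{Thm}
\begin{proof}
By introducing new variables for products, we can present $\cO(X)$ as a quotient of $C[y_1,\ldots,y_h]$ by finitely many polynomials of degree at most $2$.
Take $n=2h+2$, and name the variables $T_1,T_2,Y_1,\ldots,Y_h,Y'_1,\ldots,Y'_h$.
Our quadratic forms are the $Y_iT_2-Y'_iT_1$, together with one form
\[
bT_1T_2+\sum_ib_iY_iT_2+\sum_{i,j}b_{ij}Y_iY'_j
\]
for each defining polynomial $b+\sum b_iy_i+\sum b_{ij}y_iy_j$.
None of them has a square term.

Let $\sigma=\{1,2\}$.
A point $y\in X(C')$ gives the $\sigma$-zero $(1,1,y,y)$.
Conversely, a $\sigma$-zero gives the point with coordinates $y_i=Y_i/T_1=Y'_i/T_2$.
Thus a $C$-algebra $C'$ has a $\sigma$-zero if and only if $X(C')\neq\emptyset$.

Let $R$ be the ring of Definition \ref{def:R} for these forms, and let $M_i=R/x_iR$.
The assertions about $R$ follow from Lemma \ref{lem:Rbasic}.
Since $R$ is finite over $C$ and $\fa$ is nilpotent,
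\begin{equation}\label{eq:tilde}
\widetilde R=R\otimes_C\widetilde C\qquad\text{and}\qquad\widetilde R/\fa\widetilde R=\widetilde C.
\end{equation}
As there are no square terms, the $i$th coordinate vector is an $\{i\}$-zero in $\widetilde C$.
So $\vpd_RM_i<\infty$ by Theorem \ref{thm:criterion}\ref{cr:construct}.

The ring $R_\fp=R\otimes_CC_\fp$ is the one attached to the same forms over $C_\fp$, so we may assume $\fp=\fm_C$.
Now \ref{un:ci} and \ref{un:fiber} follow from Theorem \ref{thm:criterion} and Remark \ref{rem:finitefield}.
Part \ref{un:vpd} follows from Theorem \ref{thm:criterion} and \eqref{eq:tilde}, as the residue field of $\widetilde R$ is infinite.
\end{proof}

\section{Direct sums}\label{sec:sum}

\begin{Thm}\label{thm:sum}
Let $k$ be a field.
Let $R$ be the ring of Definition \ref{def:R} for $C=k$, $n=2$, and the single form $T_1T_2$.
Let $M_i=R/x_iR$.
Then $R$ is an Artinian Gorenstein local $k$-algebra of length $648$, and the following hold.
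\begin{enumerate}[label=$(\roman*)$]
\item\label{sum:each} $\vpd_RM_i<\infty$ and $\CI_RM_i<\infty$ for $i=1,2$.
\item\label{sum:sum} $\CI_R(M_1\oplus M_2)=\infty$.
\item\label{sum:tensor} $\Tor^R_j(M_1,M_2)=0$ for $j>0$, and $\CI_R(M_1\otimes_RM_2)=\infty$.
\item\label{sum:compose} For $R_1=R/(x_1)$ and $R_2=R/(x_1,x_2)$, both $\CI_RR_1$ and $\CI_{R_1}R_2$ are finite, while $\CI_RR_2=\infty$.
\end{enumerate}
\end{Thm}
\begin{proof}
Here $B$ has length $9$, the ring $A$ has rank $12$ over $B$, and $R$ has rank $72$ over $B$.
The ring $R$ is Gorenstein by Lemma \ref{lem:Rbasic}.
Applying Theorem \ref{thm:criterion}\ref{cr:construct} to the zeros $(1,0)$ and $(0,1)$ in $\widetilde k$ gives \ref{sum:each}.

The form $T_1T_2$ has no $\{1,2\}$-zero in a nonzero ring.
By Theorem \ref{thm:criterion}\ref{cr:extract} and Remark \ref{rem:finitefield}, no quasi-deformation is adapted to $M_{\{1,2\}}=M_1\oplus M_2$ or to $S_{\{1,2\}}=M_1\otimes_RM_2$.
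The vanishing of $\Tor$ is contained in Discussion \ref{discu:modules}.
This proves \ref{sum:sum} and \ref{sum:tensor}.

In \ref{sum:compose}, only $\CI_{R_1}R_2$ remains.
The algebra $D=k[x_2]_{(x_2)}$, with $x_1$ acting as $0$, is admissible.
The element $x_2$ is a nonzerodivisor of $Q=\cR(D)$, and we have $Q/x_2^3Q=R_1$ and $Q/x_2Q=R_2$.
So $Q\to R_1$ is a deformation with $\pd_QR_2=1$.
\end{proof}

\begin{Cor}\label{cor:twoofthree}
Over the ring of Theorem \ref{thm:sum}, there are short exact sequences of finite modules in which exactly one term has infinite complete intersection dimension, and this term can be in any of the three positions.
\end{Cor}
\begin{proof}
Put $M=M_1\oplus M_2$ and $M_2'=x_2R$.
Every quasi-deformation is adapted to $R$, so $M_1\oplus R$ and the syzygy $M_2'$ of $M_2$ have finite complete intersection dimension.
By Discussion \ref{discu:modules}, the kernel of $x_2:R\to M_2'$ is isomorphic to $M_2$.
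The required sequences are
\begin{gather*}
0\to M\to M_1\oplus R\to M_2'\to0,\qquad 0\to M_1\to M\to M_2\to0,\\
0\to M_2'\to M_1\oplus R\to M\to0.\qedhere
\end{gather*}
\end{proof}

\begin{Rem}\label{rem:simplicial}
With more summands, every pattern occurs.
Let $\Delta$ be a simplicial complex on $\{1,\ldots,d\}$, and let $X$ be the spectrum of its Stanley--Reisner ring over $C=k$.
Carry out the proof of Theorem \ref{thm:universal} with the vertex variables as $y_1,\ldots,y_d$, so that $Y_i$ is the variable $T_{i+2}$.
Put $N_i=M_1\oplus M_2\oplus M_{i+2}$.
For a nonempty set $\tau$ of vertices, Theorem \ref{thm:criterion} shows that $\bigoplus_{i\in\tau}N_i$ has finite complete intersection dimension if and only if $X$ has a point at which $y_i\neq0$ for all $i\in\tau$.
This happens exactly when $\tau\in\Delta$.
\end{Rem}

\section{Virtual and upper dimensions}\label{sec:compare}

We prove Theorem \ref{thm:compareIntro} by four choices of $C$ and $X$.
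Each time, $R$ and $M$ are given by Theorem \ref{thm:universal}.
The ring $C$ will be Gorenstein and essentially of finite type over a field, so the same holds for $R$ \cite[Theorem 23.4]{Mat86}.

\begin{Lem}\label{lem:square}
Let $C$ be a local ring with $\fm_C=zC\neq0$, and let $C\to C'$ be a flat local map with regular closed fiber.
Then $z$ is not a square in $C'$.
\end{Lem}
\begin{proof}
The quotient of $C'$ by lifts of a regular system of parameters of the closed fiber is still flat over $C$ \cite[Corollary to Theorem 22.5]{Mat86}.
So we may assume $\fm_{C'}=zC'$.
If $z=y^2$, then $y\in zC'$, hence $z\in z^2C'$ and $z=0$ in $C'$.
This contradicts faithful flatness.
\end{proof}

\begin{Exam}\label{exam:upper}
Let $k$ be a field, let $C=k[z]/(z^2)$, and let $X$ be defined by $y^2=z$.
Then $X$ has a point in the flat local $C$-algebra $C[y]/(y^2-z)$, so $\CI_RM<\infty$.
Lemma \ref{lem:square} gives $\CIu_RM=\infty$, and hence $\vpd_RM=\infty$.
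This proves Theorem \ref{thm:compareIntro}\ref{cmp:upper}.
\end{Exam}

\begin{Exam}\label{exam:lci}
Let $k$ be a field, and let $Z$ be the quotient of $k[y_{ij}\mid1\leq i\leq2,\ 1\leq j\leq3]$ by the $2\times2$ minors of the matrix $(y_{ij})$.
It is a graded Cohen--Macaulay ring of dimension $4$.
It is therefore finite free over $k[\theta]=k[\theta_1,\ldots,\theta_4]$, where the $\theta_i$ are a homogeneous system of parameters.
Let $C=k[\theta]_{(\theta)}$ and $X=\Spec(Z\otimes_{k[\theta]}C)$.
As $\cO(X)$ is local and flat over $C$, we have $\CI_RM<\infty$.

Suppose that $X(C')\neq\emptyset$ for a flat local map $C\to C'$ whose closed fiber is a complete intersection.
Since $\theta$ is a regular sequence in $C'$, the ring $C'$ is a complete intersection, and so are its localizations \cite{Avr75}.
After localizing at a minimal prime of $(\theta)C'$ and completing, we may assume $C'$ is complete of dimension $4$ and $(\theta)C'$ is $\fm_{C'}$-primary.
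The point of $X$ gives a $2\times3$ matrix $(y_{ij})$ over $C'$ with vanishing $2\times2$ minors.
Its entries generate an $\fm_{C'}$-primary ideal, because $(y_{ij})$ and $(\theta)$ have the same radical in $Z$.

On the punctured spectrum $U$ of $C'$, the image of this matrix is thus an invertible sheaf.
By Grothendieck's theorem, the punctured spectrum of a local complete intersection of dimension at least $4$ has trivial Picard group \cite[Expos\'e XI, Th\'eor\`eme 3.13]{SGA2}.
So the matrix factors as $\cO_U^3\to\cO_U\to\cO_U^2$.
Since $\Gamma(U,\cO_U)=C'$, we get $y_{ij}=p_ip'_j$ with $p_i,p'_j\in C'$.
The product $(p_1,p_2)(p'_1,p'_2,p'_3)$ is $\fm_{C'}$-primary, so one of its factors is too.
This is impossible in dimension $4$.
Theorem \ref{thm:universal}\ref{un:fiber} now gives Theorem \ref{thm:compareIntro}\ref{cmp:lci}.
\end{Exam}

\begin{Exam}\label{exam:vpdloc}
Let $C=\bC[z]_{(z)}$, let $X$ be defined by $y^2=1+z$, and let $\fp=0$.
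The element $1+z$ is a square in $\widetilde C=\bC[[z]]$, so $\vpd_RM<\infty$.
It is not a square in $\widetilde{C_\fp}=\bC(z)$, so $\vpd_{R_\fp}M_\fp=\infty$.
It becomes a square in a field extension of $\bC(z)$, so $\CIu_{R_\fp}M_\fp<\infty$.
This proves Theorem \ref{thm:compareIntro}\ref{cmp:vpdloc}.
\end{Exam}

\begin{Exam}\label{exam:upperloc}
Let $k=\bF_2(b)$ with $b$ transcendental, and let $C=k[z_1,z_2]_{(z_1,z_2)}$.
Put $z=z_1^2+bz_2^2$, and let $X$ be defined by $y^2=z$.
The element $z$ is a square in $C\otimes_kk(\sqrt b)$, a flat local $C$-algebra whose closed fiber is a field.
So $\CIu_RM<\infty$.
On the other hand, $\fp=zC$ is prime because $b$ is not a square in $k$.
Lemma \ref{lem:square}, applied to $C_\fp$, gives $\CIu_{R_\fp}M_\fp=\infty$.
This proves Theorem \ref{thm:compareIntro}\ref{cmp:upperloc}.
\end{Exam}

\begin{Rem}
All the rings $R$ constructed here are non-reduced.
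We do not know the answer to Question \ref{ques:sum} for normal domains.
\end{Rem}

\end{document}
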